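\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{eulerclassone}{Euler Class One Conjecture}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Homeo}{\mathrm{Homeo}^+(S^1)}

\begin{document}

\title{Rotation numbers and Thurston's Euler class one conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Thurston's Euler class one conjecture was disproved by Yazdi, using the fully marked surface theorem of Gabai and Yazdi, and again by Liu, using Floer homology. We give a short proof that it fails for infinitely many closed hyperbolic 3-manifolds. Our manifolds are branched covers of the 3-torus, and the obstruction comes from the Milnor--Wood inequality for a pair of pants. The classes we find are not even Euler classes of actions on the circle, which answers a question of Yazdi.
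\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed, oriented, hyperbolic 3-manifold. A transversely oriented foliation $\mathcal F$ of $M$ by surfaces is \emph{taut} if each leaf meets a loop transverse to $\mathcal F$. We only assume that foliations are $C^{\infty,0}$, so the leaves are smooth but the holonomy may be merely continuous. The tangent planes of $\mathcal F$ form an oriented bundle, with Euler class $e(\mathcal F)\in H^2(M;\Z)$.

The \emph{Thurston norm} $x$ on $H_2(M;\R)$ assigns to an integral class the least value of $|\chi(S)|$ among its embedded, oriented representatives $S$ without sphere components. Let $x^*$ be the dual norm on $H^2(M;\R)$. Thurston \cite{Thurston-norm} proved that taut foliations satisfy
\begin{equation}\label{eq:thurston}
x^*(e(\mathcal F))\le 1 .
\end{equation}
They also satisfy the \emph{parity condition} $e(\mathcal F)\in 2H^2(M;\Z)$, since $e(\mathcal F)$ reduces modulo $2$ to $w_2(M)=0$. With parity understood, Thurston proposed the following converse \cite[Conjecture 3]{Thurston-norm}.

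\begin{eulerclassone}[Thurston]
Each $a\in 2H^2(M;\Z)$ with $x^*(a)=1$ is the Euler class of a taut foliation of $M$.
\end{eulerclassone}

Gabai showed that the vertices of the dual unit ball are realized; see \cite{GY}. Yazdi \cite{Yazdi} found infinitely many counterexamples to the conjecture. His proof uses the fully marked surface theorem \cite{GY} to produce a compact leaf, and then classifies the taut foliations of certain sutured solid tori. Liu \cite{Liu} later found counterexamples among the finite covers of any given $M$. His proof goes through symplectic fillings, the isomorphisms between several Floer homologies, and virtual specialness. See \cite{Yazdi-survey} for a survey.

We give a new proof of Yazdi's theorem which needs none of these tools, and which has a stronger conclusion. For a representation $\rho\colon\pi_1(M)\to\Homeo$, let $e(\rho)$ be the Euler class of the associated flat circle bundle.

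\begin{maintheorem}
Infinitely many closed hyperbolic 3-manifolds $M$ carry a class $a\in 2H^2(M;\Z)$ with $x^*(a)=1$ which is not the Euler class of a taut foliation, even with real coefficients. In fact $e(\rho)\neq a$ in $H^2(M;\R)$ for every representation $\rho\colon\pi_1(M)\to\Homeo$.
\end{maintheorem}

The second sentence gives a negative answer to \cite[Question 9.3]{Yazdi}. It implies the first by Thurston's universal circle construction, as pointed out in \cite{Yazdi}.

\subsection{The key idea}

Suppose that the Euler class of a circle action takes the extreme value $\chi(S)$ on a surface $S$. Then every simple closed curve on $S$ has rotation number zero. Hence a surface $R$ bounded by such curves has an \emph{integer} relative Euler number. Now let $F$ be a closed surface made of a $2k$-fold cover of $R$, some annuli, and a number of pairs of pants that does not depend on $k$. The Euler number of $F$ then lies within a bounded distance of $2k\Z$, so for large $k$ its possible values have long gaps. The dual unit ball is convex and has no such gaps. We find the class $a$ in one of them, on the segment joining the Euler classes of two fibrations.

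\subsection{Relation to earlier work}

The strategy of making a class extremal on one surface and testing it on a second one is Yazdi's \cite{Yazdi}. The material of Section \ref{sec:euler} is classical and goes back to Milnor \cite{Milnor} and Wood \cite{Wood}; for relative Euler numbers see also \cite{BIW}. Corollary \ref{cor:zero} is an easy special case of Matsumoto's rigidity theorem \cite{Matsumoto}, and we prove it directly. Miyoshi \cite{Miyoshi} used rigidity of extremal actions to obstruct Euler classes of \emph{smooth} actions. Fibrations with different Euler classes were obtained from geodesic links in the 3-torus by McMullen and Taubes \cite{MT}. Dehn filling descriptions of such links, like the one in Lemma \ref{lem:hyp}, appear in Do, Hui and Purcell \cite{DHP}.

\subsection{Plan of the proof}

Apart from \eqref{eq:thurston}, we quote three standard theorems, which are stated in Section \ref{sec:prelim}. Section \ref{sec:euler} proves what we need about circle actions. The manifolds and the surfaces $S$, $R$, $F$ are built in Section \ref{sec:construction}. Section \ref{sec:properties} checks hyperbolicity and finds the classes of norm one. The main theorem is proved in Section \ref{sec:proof}.

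\section{Preliminaries}\label{sec:prelim}

\subsection{The universal circle}

\begin{thm}[Thurston]\label{thm:circle}
For every taut foliation $\mathcal F$ of a closed, oriented, hyperbolic 3-manifold $M$, there is a representation $\rho\colon\pi_1(M)\to\Homeo$ with $e(\rho)=e(\mathcal F)$.
\end{thm}

The leaves of $\mathcal F$ are hyperbolic by Candel \cite{Candel}. The representation is constructed in Calegari and Dunfield \cite[Section 6]{CD}, and its Euler class is identified in Boyer and Hu \cite[Proposition 7.1]{BH}.

\subsection{Hyperbolic Dehn filling}

Let $N$ be an orientable hyperbolic 3-manifold of finite volume, with a homology basis $\mu,\lambda$ chosen on each cusp. Let $(r,s)\in\Z^2$ be nonzero and $d=\gcd(r,s)$. The \emph{$(r,s)$-filling} of a cusp attaches a solid torus with meridian $(r\mu+s\lambda)/d$, whose core is given cone angle $2\pi/d$.

\begin{thm}[Thurston {\cite[Section 5.8]{Thurston-notes}}; see also {\cite[Appendix B]{BP}}]\label{thm:filling}
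If every cusp of $N$ is filled, and $|r|+|s|$ is sufficiently large on each cusp, then the resulting closed orbifold is hyperbolic.
\end{thm}

\subsection{The Borromean rings}

\begin{thm}[see \cite{Thurston-notes,HP}]\label{thm:borromean}
The complement in $\R^3/\Z^3$ of three disjoint closed geodesics, one parallel to each coordinate axis, is homeomorphic to the complement of the Borromean rings. It is hyperbolic of finite volume.
\end{thm}

\section{Relative Euler number}\label{sec:euler}

Let $\widetilde G$ be the group of increasing homeomorphisms of $\R$ that commute with $r\mapsto r+1$. It is a central extension of $\Homeo$ by $\Z$. The \emph{translation number} of $g\in\widetilde G$ is
\[ \tau(g)=\lim_{m\to\infty} g^m(r)/m, \]
which does not depend on $r$. It is invariant under conjugation, and $\tau(g^j)=j\tau(g)$ and $\tau(g+j)=\tau(g)+j$ for $j\in\Z$. If $g\le h$ pointwise, then $\tau(g)\le\tau(h)$. If $g(r)\ge r+j$ for a single $r$ and some $j\in\Z$, then iteration gives $\tau(g)\ge j$; the same holds with both inequalities reversed.

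Fix $\rho\colon\pi_1(M)\to\Homeo$. The \emph{rotation number} of a loop $c$ in $M$ is the translation number of a lift of $\rho(c)$, taken modulo $\Z$. In this section a surface is compact, oriented, and equipped with a continuous map to $M$.

\begin{definition}
Let $\Sigma$ be a connected surface with oriented boundary curves $c_1,\dots,c_b$, where $b\ge1$. Since $\pi_1(\Sigma)$ is free, its action on the circle lifts to $\tilde\rho\colon\pi_1(\Sigma)\to\widetilde G$. The \emph{relative Euler number} of $\Sigma$ is
\[ e_\rho(\Sigma)=\sum_{i=1}^b\tau(\tilde\rho(c_i))\in\R. \]
For a disjoint union of such surfaces, add over the components.
\end{definition}

Two lifts differ by a homomorphism $\pi_1(\Sigma)\to\Z$, and $\sum_i[c_i]=0$ in $H_1(\Sigma)$. So the choice of lift does not matter. Three properties are immediate from the definition and from $\tau(g^j)=j\tau(g)$.
\begin{enumerate}
\item[(E1)] If $\Sigma$ is an annulus, then $e_\rho(\Sigma)=0$.
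\item[(E2)] If $\Sigma'\to\Sigma$ is an unbranched cover of degree $d$, then $e_\rho(\Sigma')=d\,e_\rho(\Sigma)$.
\item[(E3)] If all boundary curves of $\Sigma$ have rotation number zero, then $e_\rho(\Sigma)\in\Z$.
\end{enumerate}

\begin{lem}[Additivity]\label{lem:add}
Cut a closed surface $F$ along disjoint simple closed curves into pieces $\Sigma_j$, each with nonempty boundary. Then, up to a sign that depends only on conventions,
\[ \langle e(\rho),[F]\rangle=\sum_j e_\rho(\Sigma_j). \]
\end{lem}

\begin{proof}
Let $E\to F$ be the flat circle bundle. A lift $\tilde\rho$ on $\Sigma_j$ defines a flat $\R$-bundle whose quotient by $\Z$ is $E|\Sigma_j$. Choose a section of it, and project it to a section $s_j$ of $E|\Sigma_j$. For a boundary curve $c$, the element $\tilde\rho(c)$ is the holonomy around $c$, followed continuously in a trivialization in which $s_j$ is constant.

Orient each cutting curve $c$, and let $m_c$ be the number of times the section on its right winds relative to the section on its left. The translation numbers of the two lifted holonomies differ by $m_c$. The two sides induce opposite boundary orientations on $c$, so this difference is the contribution of $c$ to $\sum_j e_\rho(\Sigma_j)$. Finally, $\sum_c m_c$ is the obstruction to a global section of $E$, that is, the Euler number.
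\end{proof}

\begin{lem}[Milnor--Wood]\label{lem:pants}
A pair of pants $P$ satisfies $|e_\rho(P)|\le1$. If equality holds, then each boundary curve of $P$ has rotation number zero.
\end{lem}

\begin{proof}
We have $e_\rho(P)=\tau(g)+\tau(h)-\tau(gh)$, where $g,h\in\widetilde G$, and $g$ lifts the holonomy of any prescribed boundary curve. Choose the lift so that $0\le\tau(g)<1$.

If $\tau(g)=0$, then $r-1<g(r)<r+1$ for all $r$. Thus $h-1\le gh\le h+1$, and $|e_\rho(P)|\le1$.

If $\tau(g)>0$, then $r<g(r)<r+1$ for all $r$. Thus $h\le gh\le h+1$, and
\[ -1<\tau(g)-1\le e_\rho(P)\le\tau(g)<1. \qedhere \]
\end{proof}

\begin{cor}\label{cor:zero}
Let $S$ be a closed, connected surface of genus at least two, and suppose that $|\langle e(\rho),[S]\rangle|=|\chi(S)|$. Then every simple closed curve on $S$ has rotation number zero.
\end{cor}

\begin{proof}
This is clear for an inessential curve. An essential curve is part of a decomposition of $S$ into $|\chi(S)|$ pairs of pants. By Lemma \ref{lem:add}, equality holds in Lemma \ref{lem:pants} for each of them.
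\end{proof}

\section{Construction of the 3-manifolds}\label{sec:construction}

Fix an integer $n\ge2$ and a multiple $k$ of $n$ with $k>6n$.

\medskip
\noindent\textbf{Step I}: \textit{A link $L$ in the 3-torus.}
\smallskip

Let $Q=\R^2/\Z^2$ and pick $q\in Q$. Choose oriented simple closed geodesics $\alpha,\beta,\gamma,\delta$ in $Q$ that miss $q$, with homology classes
\[ [\alpha]=(1,k),\qquad [\beta]=(-1,k),\qquad [\gamma]=(0,1),\qquad [\delta]=(1,0). \]
The group $\pi_1(Q-q)$ is free on $\delta$ and $\gamma$. Let $\phi$ be the Dehn twist about $\gamma$ that sends $\delta$ to $\delta\gamma$, supported in an annulus $U\subset Q-q$. A nonseparating oriented simple closed curve in a once-punctured torus is determined up to isotopy by its homology class. So in $Q-q$ the curve $\alpha$ is isotopic to $\phi^k(\delta)$, and $\beta$ is isotopic to the reverse of $\phi^{-k}(\delta)$. In particular, $\beta$ and $\alpha$ are freely homotopic in $Q-q$ to the two factors in the identity
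\begin{equation}\label{eq:word}
(\gamma^k\delta^{-1})(\delta\gamma^k)=\gamma^{2k}.
\end{equation}

Let $T=Q\times\R/\Z$, with coordinates $(u,v)$ on $Q$ and $t$ on $\R/\Z$. Consider the oriented circles
\[ A=\alpha\times\{0\},\qquad B=\beta\times\{\tfrac12\},\qquad V=\{q\}\times\R/\Z,\qquad C=\gamma\times\{0\}. \]
Our link is $L=A\cup B\cup V$. The auxiliary circle $C$ satisfies $[A]+[B]=2k[C]$ in $H_1(T;\Z)$.

\medskip
\noindent\textbf{Step II}: \textit{The manifold $M=M(n,k)$.}
\smallskip

Let $T'=\R^3/(2\Z\times\Z\times\Z)$, a double cover of $T$. The preimage $L'$ of $L$ consists of two lifts of $V$ and two circles with translation vectors $(2,2k,0)$ and $(-2,2k,0)$. If the lifts of $V$ are oriented oppositely, then $[L']=4k\,(0,1,0)$, which vanishes in $H_1(T';\Z/n)$. By Poincar\'e duality and the exact sequence of the pair $(T',T'-L')$, some homomorphism $H_1(T'-L')\to\Z/n$ sends every meridian to a generator. Let $M$ be the corresponding $n$-fold cyclic cover of $T'$ branched along $L'$.

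The manifold $M$ is closed and connected. Orient it so that the composite
\[ p\colon M\longrightarrow T \]
has degree $2n$. The map $p$ is a covering away from $L$. Near each point of $p^{-1}(L)$ it has the form $(w,s)\mapsto(w^n,s)$, where the target $\mathbb C\times\R$ is a Euclidean chart of $T$ in which $L$ is the axis $\{0\}\times\R$.

For an oriented circle $K\subset T$, let $K^*\in H^2(M;\Z)$ be the pullback under $p$ of its Poincar\'e dual.

\medskip
\noindent\textbf{Step III}: \textit{The surfaces $S_1$, $S_2$, $R$ and $F$.}
\smallskip

Put
\[ S_1=p^{-1}\big(Q\times\{\tfrac14\}\big),\qquad S_2=p^{-1}\big(Q\times\{\tfrac34\}\big),\qquad R=p^{-1}\big(\gamma\times[\tfrac14,\tfrac34]\big). \]
Each $S_i$ is an $n$-fold cover of a torus in $T'$, totally ramified over two points. So it is connected, and $\chi(S_i)=2-2n$. The annulus $\gamma\times[\frac14,\frac34]$ meets $L$ transversely in one interior point. So $R$ is a branched cover of this annulus, and $\partial R$ consists of simple closed curves on $S_1\cup S_2$.

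Let $\alpha',\beta'\subset Q-q$ be geodesics parallel to, and disjoint from, $\alpha$ and $\beta$ respectively. By \eqref{eq:word}, there is a map from a pair of pants $P$ to $Q-q$ whose boundary circles cover $\alpha'$ once, $\beta'$ once, and $\gamma$ exactly $2k$ times. Place one copy of this map at height $t=\frac14$ and another at height $t=\frac34\equiv-\frac14$. Join their corresponding boundary circles by three annuli:
\[ \alpha'\times[-\tfrac14,\tfrac14],\qquad \beta'\times[\tfrac14,\tfrac34],\qquad \text{the connected $2k$-fold cover of }\gamma\times[\tfrac14,\tfrac34]. \]
This defines a map $\iota\colon F_0\to T$, where $F_0$ is the double of $P$, a closed orientable surface of genus two. Only the third annulus meets $L$, and it does so transversely, in points of $B$. In particular $\iota$ misses $V$. Also, $\iota$ meets $C$ transversely in exactly one point, which lies on the first annulus. Orient $F_0$ so that this intersection is positive.

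Let $F=\{(y,m)\in F_0\times M : \iota(y)=p(m)\}$, with its projection to $M$. It is a branched cover of $F_0$ of degree $2n$, hence a closed oriented surface, possibly disconnected. The preimage of the two copies of $P$ is an unbranched cover of them, with Euler characteristic $-4n$. Taking the preimages of the three annuli as well, we find that
\begin{equation}\label{eq:pieces}
\text{$F$ can be cut into $4n$ pairs of pants, some annuli, and an unbranched $2k$-fold cover of $R$.}
\end{equation}
Orient $S_i$ by pulling back the orientation of $Q$. Since $p_*[S_i]=2n[Q]$ and $p_*[F]=2n\,\iota_*[F_0]$, intersection numbers in $T$ give
\begin{equation}\label{eq:pairings}
\langle V^*,[S_i]\rangle=\langle C^*,[F]\rangle=2n,\qquad
\langle C^*,[S_i]\rangle=\langle V^*,[F]\rangle=0 .
\end{equation}

\section{Properties of the constructed manifolds}\label{sec:properties}

\begin{lem}[Hyperbolicity]\label{lem:hyp}
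There is an $n_0$ such that $M(n,k)$ is hyperbolic whenever $n\ge n_0$.
\end{lem}

\begin{proof}
Let $N$ be the complement in $T$ of the five circles
\[ \delta\times\{0\},\qquad \gamma\times\{\tfrac14\},\qquad \delta\times\{\tfrac12\},\qquad \gamma\times\{\tfrac34\},\qquad V. \]
It does not depend on $n$ or $k$. Its quotient by the free involution $t\mapsto t+\frac12$ is the manifold of Theorem \ref{thm:borromean}, so $N$ is hyperbolic of finite volume.

Thicken the annuli $U\times\{\frac14\}$ and $U\times\{\frac34\}$ slightly in the $t$ direction, and remove the interiors of these two solid tori from $T$. Apply $\phi^k$ on the levels $-\frac14\le t\le\frac14$, and $\phi^{-k}$ on the levels $\frac14\le t\le\frac34$. Since $\phi$ is the identity outside $U$, this is a homeomorphism of what remains. It carries $(\delta\times\{0,\frac12\})\cup V$ to a link isotopic to $L$. On each of the two boundary tori it carries a curve of class $\mu\pm2k\lambda$ to the meridian $\mu$, where $\lambda$ is the horizontal longitude.

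Let $O$ be the orbifold with underlying space $T$ and cone angle $2\pi/n$ along $L$. We have shown that $O$ is obtained from $N$ by $(1,\pm2k)$-filling on two cusps and $(n,0)$-filling on the other three. As $k>n$, Theorem \ref{thm:filling} shows that $O$ is hyperbolic for large $n$. The map $p\colon M\to O$ is an orbifold covering, so $M$ is hyperbolic too.
\end{proof}

From now on assume that $n\ge n_0$.

\begin{lem}[Classes of dual norm one]\label{lem:classes}
For each integer $j$ with $0\le j\le k$, there is a class $a_j\in2H^2(M;\Z)$ such that $x^*(a_j)=1$ and
\[ \langle a_j,[S_i]\rangle=\chi(S_i)\quad(i=1,2),\qquad \langle a_j,[F]\rangle=4nj-4k(n-1). \]
\end{lem}

\begin{proof}
Consider the linear maps $f_\pm=t\pm v\colon T\to\R/\Z$. Both increase along $V$. Along $A$ and $B$, the map $f_+$ increases and $f_-$ decreases. As neither is constant on a component of $L$, the local form of $p$ shows that $f_\pm\circ p$ are submersions. So they are fibrations of $M$ over the circle, and define taut foliations. Let $e_\pm\in2H^2(M;\Z)$ be their Euler classes.

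We compute $e_\pm$ as in the Riemann--Hurwitz formula. The form $du$ is nowhere zero on the fibers of $f_\pm$. So the restriction of $p^*du$ to the fibers of $f_\pm\circ p$ vanishes only along $p^{-1}(L)$. Near a zero in a fiber it is $d\,\mathrm{Re}(cw^n)$ with $c\ne0$, and the dual vector field has index $1-n$. Hence $e_\pm$ is Poincar\'e dual to $(1-n)\,p^{-1}(L)$, where each component is oriented so that $f_\pm\circ p$ increases. For a component $K$ of $L$, the class $K^*$ is dual to $n\,p^{-1}(K)$, because $p$ has degree $n$ on meridian disks. Therefore, in $H^2(M;\R)$,
\begin{equation}\label{eq:fibrations}
e_\pm=-\big(1-\tfrac1n\big)\big(V^*\pm(A^*+B^*)\big)=-\big(1-\tfrac1n\big)\big(V^*\pm2k\,C^*\big).
\end{equation}

Define
\[ a_j=e_++2j\,C^*\in 2H^2(M;\Z). \]
The stated pairings follow from \eqref{eq:pairings} and \eqref{eq:fibrations}. In real cohomology $e_-=e_++4k(1-\frac1n)C^*$, and $0\le 2j\le4k(1-\frac1n)$. So $a_j$ lies on the segment from $e_+$ to $e_-$, and $x^*(a_j)\le1$ by \eqref{eq:thurston} and convexity. Conversely, $|\langle a_j,[S_1]\rangle|=|\chi(S_1)|\ge x([S_1])>0$, so $x^*(a_j)\ge1$.
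\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Let $M=M(n,k)$ with $n\ge n_0$, and let $a=a_2$. By Lemmas \ref{lem:hyp} and \ref{lem:classes}, $M$ is hyperbolic, $a$ satisfies the parity condition, and $x^*(a)=1$. By Theorem \ref{thm:circle}, to show that $a$ is not the real Euler class of a taut foliation it is enough to rule out representations. So suppose that $e(\rho)=a$ in $H^2(M;\R)$ for some $\rho\colon\pi_1(M)\to\Homeo$.

\medskip
\noindent\textbf{Step 1}: We have $\langle e(\rho),[S_i]\rangle=\chi(S_i)$ for $i=1,2$. By Corollary \ref{cor:zero}, every component of $\partial R$ has rotation number zero. Thus $e_\rho(R)$ is an integer, by (E3).

\medskip
\noindent\textbf{Step 2}: Apply Lemma \ref{lem:add} to the decomposition \eqref{eq:pieces} of $F$. The annuli contribute nothing, by (E1). The cover of $R$ contributes $\pm2k\,e_\rho(R)$, by (E2). Each of the $4n$ pairs of pants contributes at most $1$ in absolute value, by Lemma \ref{lem:pants}. Hence
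\[ \langle e(\rho),[F]\rangle\in 2k\Z+[-4n,4n]. \]
However, Lemma \ref{lem:classes} gives $\langle a,[F]\rangle\equiv8n\pmod{2k}$, and $4n<8n<2k-4n$ because $k>6n$. This is a contradiction.

\medskip
\noindent\textbf{Step 3}: The dual unit ball of $M(n,k)$ contains the integral points $a_0,\dots,a_k$, which are distinct since they take different values on $F$. The dual unit ball of any one manifold is bounded, and so contains only finitely many integral points. Letting $k\to\infty$, we obtain infinitely many pairwise non-homeomorphic counterexamples. \qed

\section{Further questions}

\noindent\textbf{Small first Betti number}: Our manifolds map to the 3-torus with nonzero degree, so they have $b_1\ge3$. Yazdi's counterexamples for taut foliations have $b_1=2$, the least possible value.

\begin{question}
Is there a closed hyperbolic 3-manifold with $b_1=2$ and an even class of dual norm one that is not the real Euler class of an action on the circle?
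\end{question}

\noindent\textbf{Tight contact structures}: Liu's classes \cite{Liu} are not Euler classes of weakly fillable contact structures. Our argument gives no information of this kind.

\begin{question}
Is the class $a_2$ on $M(n,k)$ the real Euler class of a tight contact structure?
\end{question}

\end{document}
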